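\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\title{On the period of the space of rational curves \\ of any degree on a cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathcal A}
\newcommand \C {\mathbb C}
\newcommand \E {\mathcal E}
\newcommand \V {\mathcal V}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\newcommand \Mbar {\overline{\mathcal M}}
\newcommand \Ktop {K_{\rm top}}
\newcommand \prim {{\rm prim}}

\DeclareMathOperator \Mor {Mor}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \NS {NS}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Res {Res}
\DeclareMathOperator \PGL {PGL}
\DeclareMathOperator \ch {ch}
\DeclareMathOperator \ev {ev}
\DeclareMathOperator \disc {disc}

\newtheorem{thm}{Theorem}
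\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand \labelenumi {(\alph{enumi})}

\begin{document}

\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth projective model of the space of rational curves of degree $d$ on a smooth cubic fourfold $Y$. For every $Y$ and every $d \ge 1$, we show that the Abel--Jacobi map is a Hodge isometry from the transcendental lattice of $Y$ onto that of $X$, where the pairing on $X$ comes from a Fujiki relation. In particular $h^{2,0}(X)=1$. We identify the integral $H^2$ of the space of free curves with a quotient of the Mukai lattice of the K3 category of $Y$. We deduce a Torelli theorem for these spaces up to stable birational equivalence.
\end{abstract}

\section*{Introduction}

The lines on a smooth cubic fourfold $Y \subset \P^5_\C$ form a hyperk\"ahler fourfold $F$. By a theorem of Beauville and Donagi \cite{bd}, the universal line identifies $H^4_\prim(Y,\Z)$ with $H^2_\prim(F,\Z)$ as Hodge structures and, up to sign, as lattices. Addington and Giovenzana \cite{ag} proved the corresponding theorem for twisted cubics. When $Y$ contains no plane, the space $M$ of generalized twisted cubics has a map $u$ onto the hyperk\"ahler eightfold $Z$ of \cite{llsvs}, and they showed that the universal curve identifies $H^4_\prim(Y,\Z)$ with $u^*H^2_\prim(Z,\Z)$. They also located the whole of $H^2(Z,\Z)$ in the Mukai lattice of Kuznetsov's K3 category; compare \cite{lpz}.

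Conics reduce to lines, and rational quartics on a very general cubic lead to a hyperk\"ahler tenfold \cite{lpz2}. In these cases one has a hyperk\"ahler manifold whose deformation type controls its second cohomology. In degree $d \ge 5$, de Jong and Starr \cite{djs} constructed a holomorphic 2-form on the space of rational curves and computed its rank, but we have not found a computation of $H^2$ in the literature. Here we determine the period in every degree and for every smooth cubic fourfold, whether or not it contains a plane.\bigskip

A map $\nu\colon \P^1 \to Y$ is \emph{free} if $\nu^*T_Y$ is globally generated. Let $R_d = R_d(Y)$ be the open subset of the Kontsevich space $\Mbar_{0,0}(Y,d)$ consisting of free maps that are birational onto their images. It is a smooth variety of dimension $3d+1$, and it is irreducible and dense by Coskun and Starr \cite{cs}. By a \emph{model} of $R_d$ we mean a smooth projective variety $X$ birational to $R_d$ on which the rational map to the Chow variety of $Y$ is regular. We write $C \subset Y \times X$ for the closure of the universal curve. The transcendental lattices $T(Y) \subset H^4(Y,\Z)$ and $T(X) \subset H^2(X,\Z)$ are the smallest saturated subgroups whose complexifications contain $H^{3,1}(Y)$ and $H^{2,0}(X)$.

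Since $X$ need not be hyperk\"ahler, we require a substitute for the Beauville--Bogomolov--Fujiki form. Suppose that $H_1(X,\Z)=0$ and that $H^{2,0}(X)$ is spanned by one form $\sigma$, of generic rank $2r>0$. Call a symmetric bilinear form $q\colon T(X) \times T(X) \to \Q$ a \emph{Fujiki form} if there is a class $\theta \in H^{4r}(X,\Q)$ with
\begin{equation} \label{fujiki}
\alpha^{2r} = q(\alpha,\alpha)^r \, \theta \qquad \text{for all } \alpha \in T(X),
\end{equation}
and if $q$ is normalized by
\begin{equation} \label{normalize}
q(\sigma,\bar\sigma) > 0, \qquad |\disc q| = \bigl[ H^2(X,\Z) : \NS(X) \oplus T(X) \bigr].
\end{equation}
There is at most one Fujiki form. Indeed $(\sigma+\bar\sigma)^{2r} \ne 0$, so \eqref{fujiki} determines $q$ up to a scalar, and \eqref{normalize} determines the scalar.

\begin{thm} \label{period}
Let $Y$ be any smooth cubic fourfold, let $d \ge 1$, and let $X$ be a model of $R_d$. Then $H_1(X,\Z)=0$, and the Abel--Jacobi map
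\[ [C]_*\colon H^4(Y,\Z) \to H^2(X,\Z) \]
is injective, with a torsion-free cokernel generated by divisor classes. In particular $h^{2,0}(X)=1$. Moreover $X$ has a Fujiki form $q$, and $[C]_*$ restricts to an isomorphism of Hodge structures
\[ T(Y) \xrightarrow{\,\sim\,} T(X) \]
that carries the intersection pairing to $-q$.
\end{thm}

\noindent For $d=3$ and $Y$ very general we can take $X=M$. Then $T(Y) = H^4_\prim(Y,\Z)$ and $T(M) = u^*H^2_\prim(Z,\Z)$, the form $q$ is that of Beauville, Bogomolov, and Fujiki, and the isometry is the one in \cite[Thm.~1]{ag}. The theorem does not extend to all curves of positive genus, since the space of plane cubics on $Y$ is rational.\bigskip

On the open variety $R_d$ we can describe all of $H^2$. Let $h$ be the hyperplane class and let $\A = \langle \O_Y, \O_Y(1), \O_Y(2) \rangle^\perp \subset D^b(Y)$. Its Mukai lattice $\Ktop(\A) \subset \Ktop(Y)$ has rank 24, and the projections $\lambda_1, \lambda_2$ of $[\O_\ell(1)], [\O_\ell(2)]$, for a line $\ell \subset Y$, span a saturated sublattice of rank 2 \cite[\S2]{at}. Let $\Phi^K\colon \Ktop(Y) \to \Ktop(R_d)$ be given by pulling back to the domain of the universal map and pushing forward. Put
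\[ m = \frac{2d}{\gcd(2,d+1)}, \qquad w_d = \frac{2\lambda_1 + (d+1)\lambda_2}{\gcd(2,d+1)}. \]

\begin{thm} \label{full}
For any smooth cubic fourfold $Y$ and any $d \ge 1$, we have $H_1(R_d,\Z)=0$, and the Abel--Jacobi map extends to an isomorphism
\begin{equation} \label{iso1}
H^4(Y,\Z) + \Z\,\frac{h^2}{m} \xrightarrow{\,\sim\,} H^2(R_d,\Z),
\end{equation}
where the sum is taken in $H^4(Y,\Q)$. The map $c_1 \circ \Phi^K$ induces an isomorphism of Hodge structures
\begin{equation} \label{iso2}
\Ktop(\A) / \langle w_d \rangle \xrightarrow{\,\sim\,} H^2(R_d,\Z),
\end{equation}
and $\Pic(R_d)$ is identified with the subgroup of Hodge classes.
\end{thm}

\noindent This is in the spirit of Segal's theorem \cite{segal} and the conjecture of Cohen, Jones, and Segal \cite{cjs}, which compare holomorphic and continuous spheres as the degree grows. For recent work in that direction see \cite{bs,dltt}, and \cite{beraldo} for a version that holds after passing to a limit over the degree. Theorem \ref{full} needs no lower bound on $d$.

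To prove it we view the space of maps $\P^1 \to Y$ as the complement of a discriminant in a complete intersection, and we resolve the discriminant by marking a base point. This is the first step of Vassiliev's method \cite{vassiliev}. Our ambient space is singular, so we use the local Lefschetz theorem where he uses Alexander duality. One obstruction remains, coming from pairs of base points, and we remove it using the monodromy of the curve of lines through a point of $Y$.\bigskip

Because the Fujiki form is intrinsic, Theorem \ref{period} has a consequence for birational geometry.

\begin{thm} \label{torelli}
Let $Y$ and $Y'$ be smooth cubic fourfolds, and suppose that $R_d(Y)$ is stably birational to $R_e(Y')$.
\begin{enumerate}
\item Either $d=e$ or $\{d,e\} = \{1,2\}$.
\item The lattices $T(Y)$ and $T(Y')$ are Hodge isometric.
\item If $Y$ lies in no Noether--Lefschetz divisor, then $Y \cong Y'$.
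\end{enumerate}
\end{thm}

\section{Proof of Theorems \ref*{period} and \ref*{full}}

\subsection{Recollections and dimension counts} \label{counts}

Cohomology has integer coefficients unless we say otherwise. Let $f$ be the equation of $Y$, and write $df_a(z)$ for its derivative at $a$ in the direction $z$, so that
\[ f(z+a) = f(z) + df_z(a) + df_a(z) + f(a). \]
Let $L \subset \C^6 \setminus 0$ be the punctured cone over $Y$. The Gysin sequence gives
\begin{equation} \label{link}
\tilde H^i(L) = 0 \text{ for } i \le 3, \qquad H^4(L) = H^4(Y)/\Z h^2.
\end{equation}
The last group is torsion-free, because $h^2 \cdot h^2 = 3$.

Let $V_d = H^0(\O_{\P^1}(d))^6$, whose elements we write as polynomials $x(t)$ of degree at most $d$, and let
\[ Q_d = \{ x \in V_d \setminus 0 \mid f(x) = 0 \}. \]
A \emph{base point} of $x$ is a point of $\P^1$ at which it vanishes. Let $N_d \subset Q_d$ be the open set of those $x$ without base points. Then $\Mor_d = N_d/\C^*$ is the space of maps $\P^1 \to Y$ of degree $d$. If $x \in N_d$ represents $\nu$, the cokernel of $df_x\colon V_d \to H^0(\O(3d))$ is $H^1(\nu^*T_Y)$.

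We use the following facts about a smooth projective variety $W$ \cite[II.3]{kollar}. In an irreducible family of maps $\P^1 \to W$ that sweeps out a dense subset, the general member is free. At a free map $\nu$, the space of maps is smooth of dimension $-K_W \cdot \nu + \dim W$, and evaluation at any point of $\P^1$ is a smooth morphism to $W$.

Following an idea of Lehmann and Tanimoto \cite{lt}, we bound families of non-free curves by means of adjoint divisors.

\begin{lem} \label{adjoint}
There are finitely many planes in $Y$. If $W \subsetneq Y$ is an irreducible subvariety of positive dimension that is not a plane, and $\tilde W$ is a resolution, then $K_{\tilde W} + 2h$ is effective.
\end{lem}
\begin{proof}
On a plane $\Pi \subset Y$, the derivatives of $f$ in the three normal directions are quadrics $g_1,g_2,g_3$ with no common zero. They form a regular sequence, so they have no linear syzygy. Hence $H^0(N_{\Pi/Y}) = 0$, which gives the first claim.

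If $W$ is a curve, the second claim follows from Riemann--Roch. Otherwise let $S \subset \tilde W$ be the preimage of a general hyperplane. By Kawamata--Viehweg vanishing, $H^0(K_{\tilde W}+2h)$ surjects onto $H^0(K_S+h)$. If $W$ is a surface, the latter has dimension $g(S)-1+\deg W > 0$.

Let $W$ be a threefold, and suppose that $H^0(K_S+h)=0$. Contract $(-1)$-curves of degree 0 on $S$ until none remain. By \cite[Thm.~3.1]{kawamata}, a nef divisor $D$ on a smooth projective surface is effective if $D-K$ is nef and big. Thus $K_S+h$ is not nef. By the cone theorem, either $S = \P^2$ and $h^2 \in \{1,4\}$, or $S$ is ruled by curves of degree 1. The first case is impossible because $3$ divides $\deg W$. So a general hyperplane section of $W$ is covered by lines, and therefore a general point $z \in W$ lies on infinitely many lines in $W$.

The Gauss map of $Y$ is finite, so its differential is injective on $T_zW$. It follows that the second fundamental form of $Y$ is not identically zero on $T_zW$, for otherwise that differential would map $T_zW$ into its one-dimensional annihilator. Hence our lines through $z$ lie on a quadric in the embedded tangent space $\mathbb T_zW \cong \P^3$. The cubic surface $\mathbb T_zW \cap Y$ then has a component of degree at most 2, so it contains a plane. By finiteness we can take the same plane for all general $z$. Projection from this plane has zero differential on $W$, so $W$ is a $\P^3$, which a smooth cubic fourfold cannot contain.
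\end{proof}

\begin{lem} \label{dims}
Let $d,e \ge 1$.
\begin{enumerate}
\item $\Mor_d$ has pure dimension $3d+4$, and the non-free maps have codimension at least $2$.
\item If $d \ge 3$, the singular locus of $\Mor_d$ has codimension at least $4$, and the maps that are not birational onto their images have codimension at least $2$.
\item The irreducible rational curves of degree $d$ that meet a given curve in $Y$ form a family of dimension at most $3d-1$.
\item The pairs of free maps $(\nu,\nu') \in \Mor_d \times \Mor_e$ with $\nu(\infty) = \nu'(\infty)$ form an irreducible variety.
\end{enumerate}
\end{lem}
\begin{proof}
(a) An irreducible family of non-free maps sweeps out a proper subvariety $W \subset Y$. If $W$ is a plane, the family has dimension at most $3d+2$. If not, its general member lifts to a free map $\tilde\nu$ to $\tilde W$, and by Lemma \ref{adjoint} its dimension is at most
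\begin{equation} \label{bound}
-K_{\tilde W} \cdot \tilde\nu + \dim W \le 2d+3 \le 3d+2.
\end{equation}
Counting equations, every component of $\Mor_d$ has dimension at least $3d+4$, and the claim follows.

(b) Singular points of $\Mor_d$ are non-free, and $2d+3 \le 3d$. So by \eqref{bound} we need only show that the singular points mapping into a given plane $\Pi$ have dimension at most $3d$. For such a map $x$, the kernel of $(g_i(x))\colon \O^3 \to \O(2d)$ is $\O(-d+k) \oplus \O(-d-k)$ for some $k \ge 0$, and $df_x$ fails to be surjective exactly when $k \ge 2$. So the maps in question lie in the closed set
\[ \Bigl\{ [x] \in \P\bigl(H^0(\O(d))^3\bigr) = \P^{3d+2} \Bigm| \text{the $g_i(x)$ have a syzygy of degree $d-2$} \Bigr\}. \]
The general conic in the net spanned by the $g_i$ is smooth, so the $g_i$ are linearly independent on a general line in $\Pi$. Let $y$ be a cover of such a line of degree $d-1$. The syzygy bundle of the $g_i(y)$ is $\O(1-d)^2$, so they have no syzygy of degree $d-2$. The same holds for the product of $y$ with any non-zero linear form on $\P^1$. These products form a line in $\P^{3d+2}$ missing our closed set, which therefore has codimension at least 2.

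Next, the $k$-fold covers of curves of degree $b=d/k$ form a family of dimension at most $3b+2k+2$. For $k \ge 2$ this is at most $3d+2$ unless $(b,k)=(1,2)$.

(c) For free curves this follows from the smoothness of evaluation, and for non-free curves from (a).

(d) The variety is smooth over $Y$, so it suffices to see that evaluation $\Mor_d \to Y$ at $\infty$ has irreducible general fiber. Choose $a \in L$ such that all maps of degree at most $d$ through $[a]$ are free. The elements of $Q_d$ with leading term $at^d$ are cut out by $3d$ equations in $\C^{6d}$. Those without base points form our fiber, which is smooth of dimension $3d$. Those with $k$ base points, counted with multiplicity, form a set of dimension $k+3(d-k) = 3d-2k$. So the whole scheme is a complete intersection, smooth in codimension 1, hence normal. It is connected, since $x(t) \mapsto \lambda^d x(t/\lambda)$ contracts it to $at^d$. Thus it is irreducible.
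\end{proof}

Finally we recall the local Lefschetz theorem. If $W$ is a local complete intersection of pure dimension, $S \subset W$ is a closed subvariety of codimension at least $c$, and $A$ is any abelian group, then the local cohomology sheaves satisfy
\begin{equation} \label{depth}
\mathcal H^i_S(A_W) = 0 \qquad \text{for } i < c.
\end{equation}
This follows by stratifying $S$ from Hamm's theorem \cite{hamm} that the link of a $c$-dimensional complete intersection germ is $(c-2)$-connected.

\subsection{Proof of (\ref*{iso1}) in degree at least three} \label{main_sec}

Fix $d \ge 3$, and write $Q = Q_d$ and $N = N_d$. Let $\Sigma_k \subset Q$ be the closed set where there are at least $k$ base points, counted with multiplicity, and let $\Sigma = \Sigma_1 = Q \setminus N$. A point of $\Sigma_k \setminus \Sigma_{k+1}$ is the product of a binary form of degree $k$ and an element of $N_{d-k}$, so by Lemma \ref{dims}(a) this stratum has dimension $3d+5-2k$. Thus $Q \cup \{0\}$ is a complete intersection of dimension $3d+5$, in which $\Sigma_k$ has codimension $2k$. Since $Q \cup \{0\}$ is contractible, \eqref{depth} gives $\tilde H^i(Q) = 0$ for $i \le 5$. In particular
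\[ H^i_\Sigma(Q) = \tilde H^{i-1}(N) \qquad \text{for } i \le 5. \]

Consider the incidence variety
\[ I = \{ (x,t) \in Q \times \P^1 \mid x(t) = 0 \}. \]
The pair $(Q \times \P^1, I)$ is a locally trivial bundle over $\P^1$, being $\mathrm{SL}_2$-equivariant. The set $\{ x \in Q \mid x(0) \ne 0 \}$ deformation retracts onto $L$ by $x(t) \mapsto x(\lambda t)$. So \eqref{link} and the Leray spectral sequence give
\begin{equation} \label{incidence}
H^i_I(Q \times \P^1) = 0 \text{ for } i \le 4, \qquad H^5_I(Q \times \P^1) = H^4(Y)/\Z h^2.
\end{equation}
Here $\alpha \in H^4(Y)$ corresponds to the coboundary of $\ev^*\alpha$, for the evaluation map $\ev\colon (Q \times \P^1) \setminus I \to Y$.

The projection $p\colon I \to \Sigma$ is finite and surjective, and it is bijective outside $\Sigma_2$. So there is an exact sequence
\[ 0 \to \Z_\Sigma \to p_*\Z_I \to \E \to 0 \]
with $\E$ supported on $\Sigma_2$. Applying $R\Hom(-,\Z_Q)$, and using Verdier duality for $Q \times \P^1 \to Q$, we obtain exact sequences
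\[ \Ext^i(\E,\Z_Q) \to H^{i+2}_I(Q \times \P^1) \to H^i_\Sigma(Q) \xrightarrow{\,\partial\,} \Ext^{i+1}(\E,\Z_Q). \]
The middle map enlarges the support to $\Sigma \times \P^1$ and integrates over $\P^1$. Integration commutes with coboundaries up to sign, so for $i=3$ this map is the Abel--Jacobi map to $H^2(N)$, up to sign.

Since $\Sigma_2$ has codimension 4, \eqref{depth} shows that for any abelian group $A$,
\begin{equation} \label{exts}
\Ext^i(\E,A_Q) = 0 \text{ for } i \le 3, \qquad \Ext^4(\E,A_Q) = \Hom\bigl(\E,\mathcal H^4_{\Sigma_2}(A_Q)\bigr).
\end{equation}
By \eqref{incidence} we conclude that $N$ is connected, that $H^1(N)=0$, and that the sequence
\[ 0 \to H^4(Y)/\Z h^2 \to H^2(N) \xrightarrow{\,\partial\,} \Ext^4(\E,\Z_Q) \]
is exact. To show that $\partial = 0$ we use the following proposition, which is proved in \S\ref{key_sec}.

\begin{prop} \label{key}
Let $d \ge 3$, and let $j\colon N \to Q$ be the inclusion. There is a closed subvariety $\Sigma' \subset \Sigma_2$, of codimension at least $5$ in $Q$, such that the map
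\[ H^2(N,\Q) \to (R^2j_*\Q)_x \]
is zero for every $x \in \Sigma_2 \setminus \Sigma'$.
\end{prop}

Taking $A = \Q/\Z$ in \eqref{exts}, we see that $\Ext^4(\E,\Z_Q)$ injects into $\Ext^4(\E,\Q_Q)$, so we may use rational coefficients. For $\gamma \in H^2(N,\Q)$, regard $\partial\gamma$ as a map of sheaves $\E \to \mathcal H^4_{\Sigma_2}(\Q)$. The connecting map commutes with restriction to open sets, so the germ of $\partial\gamma$ at $x$ depends only on the germ of $\gamma$ in $\mathcal H^3_\Sigma(\Q)_x = (R^2j_*\Q)_x$. By Proposition \ref{key}, $\partial\gamma$ takes values in the subsheaf of sections supported on $\Sigma'$. This subsheaf is $\mathcal H^4_{\Sigma'}(\Q)$, which vanishes by \eqref{depth}. Hence
\begin{equation} \label{H2N}
H^2(N) = H^4(Y)/\Z h^2.
\end{equation}

Now we descend to $R_d$. Let $\Mor_d^\circ$ be the set of free maps that are birational onto their images, and let $N^\circ \subset N$ be its preimage. By Lemma \ref{dims}, we reach $N^\circ$ by first removing the singular locus of $N$, of codimension at least 4, and then removing a set of codimension at least 2 from a smooth variety. Neither step changes $H^i$ for $i \le 2$, the first by \eqref{depth} and the second by purity.

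Let $\xi$ be the hyperplane class on $\Mor_d^\circ \subset \P(V_d)$. The Gysin sequence of the $\C^*$-bundle $N^\circ \to \Mor_d^\circ$ gives $H^1(\Mor_d^\circ)=0$ and an exact sequence
\begin{equation} \label{gysin}
0 \to \Z \xrightarrow{\,\xi\,} H^2(\Mor_d^\circ) \to H^4(Y)/\Z h^2 \to 0.
\end{equation}
On $\Mor_d^\circ \times \P^1$ we have $\ev^*h = \xi + d\,[\mathrm{pt}]$, so the Abel--Jacobi image of $h^2$ is $2d\xi$. Therefore
\[ H^2(\Mor_d^\circ) = H^4(Y) + \Z\,\frac{h^2}{2d}. \]

The map $\Mor_d^\circ \to R_d$ is a principal $\PGL_2$-bundle. Since $H^1(\PGL_2)=0$ and $H^2(\PGL_2) = \Z/2$, we get $H^1(R_d)=0$ and an exact sequence
\[ 0 \to H^2(R_d) \to H^2(\Mor_d^\circ) \to \Z/2. \]
Classes from $H^4(Y)$ descend to $R_d$. The restriction of $\xi$ to an orbit is the pullback of $\O(d)$ by $\PGL_2 \to \P^1$, which is $d$ modulo 2. This proves \eqref{iso1}.

\subsection{Proof of Proposition \ref*{key}} \label{key_sec}

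Let $P \subset Y \times F$ be the universal line, a smooth irreducible fivefold. Let $\Gamma_a$ be its fiber over $[a] \in Y$. If $\Lambda \subset \C^6$ is a hyperplane not containing $a$, then
\begin{equation} \label{gamma}
\Gamma_a = \{ [v] \in \P(\Lambda) \mid f(v) = df_v(a) = df_a(v) = 0 \}.
\end{equation}
Over a dense open set $Y^\circ \subset Y$ this is a smooth complete intersection curve, of degree 6 and genus 4. Let $\V$ be the local system on $Y^\circ$ with fibers $H^1(\Gamma_a,\Q)$.

\begin{lem} \label{monodromy}
Let $e \ge 1$ and let $\nu \in \Mor_e$ be general. Then $H^0(U,\nu^*\V)=0$ for every non-empty Zariski open set $U \subset \nu^{-1}(Y^\circ)$.
\end{lem}
\begin{proof}
Let $S = \P^1 \times_Y P$, with projection $\pi\colon S \to \P^1$. Evaluation is smooth on the space of free maps, so $S$ is smooth for general $\nu$. Also $\nu$ misses the set, of codimension at least 2, over which the fibers of $P \to Y$ are not curves. By the global invariant cycle theorem it suffices to show that $H^1(S,\O_S)=0$. For lines this goes back to Voisin \cite[\S3]{voisin}.

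Taking tangent directions embeds $P$ in the $\P^3$-bundle of lines in $T_Y$. If $\zeta$ is the relative hyperplane class, then this bundle has relative canonical class $-4\zeta-3h$. The quadric and the cubic in \eqref{gamma} cut out $P$ successively, and have classes $2\zeta+3h$ and $3\zeta+3h$. Thus $\omega_\pi = \O_S(\zeta+3h)$, and
\[ R^1\pi_*\O_S = (\pi_*\omega_\pi)^\vee = \nu^*\bigl(T_Y(-3)\bigr). \]
This has no sections, because $\Omega_Y(2)$ is globally generated. As $\pi_*\O_S = \O_{\P^1}$, the lemma follows.
\end{proof}

Fix a hyperplane $\Lambda = \ker \ell_0 \subset \C^6$. Take a general $y \in N_{d-2}$, so that the corresponding map $\nu$ is free and satisfies Lemma \ref{monodromy}; here we use $d \ge 3$. Let $U \subset \C$ be the set of $s$ with $\nu(s) \in Y^\circ$ and $\ell_0(y(s)) \ne 0$, and let $B \subset U \times U$ be the complement of the diagonal. As $y$ varies, the points
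\[ (t-s_1)(t-s_2)\,y(t), \qquad (s_1,s_2) \in B, \]
fill out $\Sigma_2$ apart from a subset of codimension at least 5 in $Q$. So it is enough to show that the pullback of $R^2j_*\Q$ to $B$ has no non-zero global section.

We describe $Q$ near these points. For $s_1 \ne s_2$ in $\C$, $y' \in V_{d-2}$, and $z_1,z_2 \in \Lambda$, put
\begin{equation} \label{chart}
x = (t-s_1)(t-s_2)\,y' + \frac{t-s_2}{s_1-s_2}\,z_1 + \frac{t-s_1}{s_2-s_1}\,z_2.
\end{equation}
This defines a map to $V_d$. We identify $B$ with a subset of the source by setting $y'=y$ and $z_1=z_2=0$. The map is \'etale along $B$: one recovers the $s_i$ locally as simple roots of $\ell_0(x)$, then $z_i = x(s_i)$, and then $y'$. Near $B$, a base point of $x$ must be one of these two roots. So $x$ has a base point if and only if $z_1=0$ or $z_2=0$.

Expand $x = z_i + a_i(t-s_i) + b_i(t-s_i)^2 + \dotsb$, and let $G$ be the quotient in the Euclidean division of $f(x)$ by $(t-s_1)^3(t-s_2)^3$. Then $f(x)=0$ if and only if $G=0$ and
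\[ f(z_i) = df_{z_i}(a_i) = df_{a_i}(z_i) + df_{z_i}(b_i) = 0 \qquad (i=1,2). \]
Blow up the origin in both copies of $\Lambda$, writing $z_i = \epsilon_i v_i$ with $[v_i] \in \P(\Lambda)$. In the blowup, let $\tilde Q$ be defined by $G=0$ and
\[ f(v_i) = df_{v_i}(a_i) = df_{a_i}(v_i) + \epsilon_i\,df_{v_i}(b_i) = 0 \qquad (i=1,2), \]
and let $E_i = \{\epsilon_i=0\} \subset \tilde Q$. Near $B$, the space $\tilde Q$ is proper over the preimage of $Q$ in the chart \eqref{chart}, and $\tilde Q \setminus (E_1 \cup E_2)$ maps isomorphically to the preimage of $N$.

When $\epsilon_1=\epsilon_2=0$ we have $G = f(y')$ and $a_i = \pm(s_1-s_2)\,y'(s_i)$. The map $y' \mapsto f(y')$ is a submersion at $y$, because $\nu$ is free. The other equations are those of the smooth complete intersections \eqref{gamma}, so they are submersive in the $[v_i]$. Hence all our equations have independent differentials even after restriction to $\epsilon_1=\epsilon_2=0$. It follows that over $B$ the space $\tilde Q$ is smooth, and $E_1$ and $E_2$ are smooth divisors meeting transversely. The fiber of $\tilde Q$ over $(s_1,s_2) \in B$ is $\Gamma_{y(s_1)} \times \Gamma_{y(s_2)}$, and the normal bundle of $E_i$ is the pullback of $\O(-1)$ from the $i$th copy of $\P(\Lambda)$.

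Let $K_s \to \Gamma_{y(s)}$ be the circle bundle of $\O(-1)$. The real oriented blowup of $\tilde Q$ along $E_1$ and $E_2$ is a manifold with corners. Its interior is $\tilde Q \setminus (E_1 \cup E_2)$, and its restriction to $B$ is the bundle with fibers $K_{s_1} \times K_{s_2}$. By proper base change, the pullback of $R^2j_*\Q$ to $B$ is the local system with fibers $H^2(K_{s_1} \times K_{s_2},\Q)$.

The Euler class of $K_s$ is non-zero, so the Gysin sequence identifies both $H^1(K_s,\Q)$ and $H^2(K_s,\Q)$ with $H^1(\Gamma_{y(s)},\Q)$. Our local system is therefore
\[ (\nu^*\V \boxtimes \Q) \oplus (\nu^*\V \boxtimes \nu^*\V) \oplus (\Q \boxtimes \nu^*\V). \]
Since $\pi_1(B)$ surjects onto $\pi_1(U) \times \pi_1(U)$, Lemma \ref{monodromy} shows that it has no non-zero section. This proves Proposition \ref{key}.

\subsection{Proof of (\ref*{iso1}) for lines and conics} \label{low}

The variety $F$ is simply connected, and $[P]_*\colon H^4(Y) \to H^2(F)$ is an isomorphism \cite[Prop.~4]{bd}. By Lemma \ref{dims}(a), the complement of $R_1$ in $F$ has codimension at least 2. This settles $d=1$.

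For $d=2$, let $X_2 \to F$ be the $\P^3$-bundle of pairs $\ell \subset \Pi$, where $\Pi$ is a plane in $\P^5$. Let $g$ and $\eta$ be the Pl\"ucker classes of $\ell$ and $\Pi$, so that $H^2(X_2) = H^2(F) \oplus \Z\eta$ and $g = [P]_*h^2$. Dividing $f|_\Pi$ by the equation of $\ell$ gives the equation of the residual conic, with values in a line bundle of class $\eta-g$. Its discriminant is a divisor $\Delta \subset X_2$ of class
\[ 2\eta+3(\eta-g) = 5\eta-3g. \]
The smooth sevenfolds $X_2 \setminus \Delta$ and $R_2$ agree outside subsets of codimension at least 2, namely the non-free conics and the conics in planes of $Y$.

We claim that $\Delta$ is integral and smooth in codimension 1. If $\Pi \not\subset Y$ and the residual conic is a union of two distinct free lines, then the restriction of $T_Y$ to it has no $H^1$. So the node can be smoothed to first order, and $\Delta$ is smooth at this point. Such points form an irreducible set by Lemma \ref{dims}(d). The other points of the sixfold $\Delta$ form a set of dimension at most 4. Indeed, those with $\Pi \subset Y$ have dimension at most 2. Line pairs that include a non-free line have dimension at most 4 by Lemma \ref{dims}(a) and (c). Double lines have dimension 4, since there is one plane tangent to $Y$ along a free line, whose normal bundle is $\O(1) \oplus \O^2$, and a pencil of them along a non-free line, whose normal bundle is $\O(1)^2 \oplus \O(-1)$.

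Next, $\Delta$ is dominated by $P \times_{Y^\circ} P$. As $\V$ has no non-zero global section, the Albanese map of a smooth compactification of this variety contracts the fibers $\Gamma_a \times \Gamma_a$. So it factors rationally through $Y$, and is constant. Thus a resolution of $\Delta$ has $H^1=0$. The singular locus of $\Delta$ has codimension at least 2, and exceptional divisors are independent in cohomology, so the smooth locus has $H^1(\Delta^{\rm sm})=0$ as well. The group $H^3_\Delta(X_2)$ injects into $H^1(\Delta^{\rm sm})$, and we conclude that
\[ H^1(R_2) = 0, \qquad H^2(R_2) = H^2(X_2)/\Z[\Delta]. \]

The line and the residual conic together make up $\Pi \cap Y$, so on $X_2$ we have $[C]_*\alpha = (\alpha \cdot h^2)\,\eta - [P]_*\alpha$. Hence
\begin{equation} \label{conics}
H^2(X_2) = [C]_*H^4(Y) \oplus \Z\eta, \qquad [\Delta] = 3\,[C]_*h^2 - 4\eta.
\end{equation}
Therefore $H^2(R_2) = H^4(Y) + \Z\cdot\tfrac34h^2 = H^4(Y) + \Z\cdot\tfrac14h^2$, as required.

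\subsection{End of the proof of Theorem \ref*{full}} \label{mukai}

For all $d$ we now know that $H^1(R_d)=0$ and that $H^2(R_d)$ is torsion-free. So $H_1(R_d)=0$.

Identify $H^2(R_d)$ with the left-hand side of \eqref{iso1}, and write $\xi = h^2/2d$. Let $\kappa \in \Ktop(Y)$ have $c_1(\kappa) = kh$. Applying Riemann--Roch to the trivial family $\Mor_d^\circ \times \P^1 \to \Mor_d^\circ$, we find that
\[ c_1(\Phi^K(\kappa)) = \ch_2(\kappa) + k\xi. \]
In particular $c_1 \circ \Phi^K$ respects Hodge structures, and it sends $[\O_Y(k)]$ to $k(kd+1)\xi$. The projections defining the $\lambda_i$ are
\begin{align*}
\lambda_1 &= [\O_\ell(1)] - [\O_Y(1)] + 4[\O_Y], \\
\lambda_2 &= [\O_\ell(2)] - [\O_Y(2)] + 4[\O_Y(1)] - 6[\O_Y].
\end{align*}
Their images are $-(d+1)\xi$ and $2\xi$, which together generate $\Z h^2/m$.

Because $H^*(Y)$ is torsion-free, every $\alpha \in H^4(Y)$ is the leading term of the Chern character of some $\kappa \in \Ktop(Y)$, and this $\kappa$ maps to $\alpha$. Projecting $\kappa$ to $\Ktop(\A)$ changes it by a combination of the classes $[\O_Y(k)]$, whose images lie in $\Z h^2/m$. So $\Ktop(\A) \to H^2(R_d)$ is surjective. Its kernel has rank $24-23=1$ and contains the primitive vector $w_d$. This proves \eqref{iso2}.

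Let $X$ be a projective resolution of the coarse space of $\Mbar_{0,0}(Y,d)$ that is an isomorphism over $R_d$, and let $D_i$ be the prime divisors in $X \setminus R_d$. The cokernel of $H^2(X) \to H^2(R_d)$ is finite by \eqref{iso1}. It is also torsion-free, as it embeds in $H^1$ of a smooth dense open subset of $\bigcup D_i$. So we have an exact sequence
\begin{equation} \label{boundary}
0 \to \bigoplus \Z D_i \to H^2(X) \to H^2(R_d) \to 0.
\end{equation}
Moreover $H_1(X)=0$, since it is a quotient of $H_1(R_d)$. The description of $\Pic(R_d)$ now follows from the Lefschetz $(1,1)$ theorem on $X$.

\subsection{Proof of Theorem \ref*{period}: the integral Hodge structure} \label{integral}

Any two models are dominated by a third. Under a birational morphism of models, $H^2$ acquires a direct summand spanned by exceptional divisors, and $[C]_*$ commutes with pullback because $C \to X$ has one-dimensional fibers. So it is enough to treat one model, and we take the $X$ of \S\ref{mukai}.

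By \eqref{iso1} and \eqref{boundary}, the map $[C]_*$ is injective, and its cokernel is generated by the $D_i$ and by a lift of $h^2/m$. These are divisor classes, so $h^{2,0}(X)=1$. We must show that the cokernel is torsion-free. For $d=1$ this is clear, and for $d=2$ it follows from \eqref{conics} by pushing forward from a model that dominates $X_2$. So let $d \ge 3$.

Choose a smooth projective compactification $X'$ of $\Mor_d^\circ$ that maps both to $X$ and to $\P(V_d)$, and let $D_i'$ be its boundary divisors. By \eqref{gysin} and the vanishing of $H^1(\Mor_d^\circ)$, the classes $\xi$ and $D_i'$ form a basis for the kernel of the restriction
\[ H^2(X') \to H^2(N^\circ) = H^4(Y)/\Z h^2. \]
This kernel is saturated.

The class $H = [C]_*h^2$ is that of the divisor of curves meeting a linear space of codimension 2, so it is the pullback of the hyperplane class of the Chow variety. The Chow form of the curve given by $x$ is the resultant $\Res(\ell(x),\ell'(x))$, viewed as a function of two linear forms $\ell,\ell'$ on $\C^6$. It has degree $2d$ in $x$. Thus on $X'$ we have
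\[ H = 2d\,\xi - \sum n_i D_i', \]
where $\sum n_iD_i'$ is the base scheme of the system of resultants.

Return to the space $\tilde Q$ of \S\ref{key_sec}. Every resultant vanishes on $E_1$. On the other hand $\ell_0(x) = (t-s_1)(t-s_2)\,\ell_0(y')$, so
\[ \Res(\ell_0(x),\ell'(x)) = \pm\,\epsilon_1\epsilon_2\,\ell'(v_1)\,\ell'(v_2)\,\Res(\ell_0(y'),\ell'(x)). \]
Near a given point over $B$, this is $\epsilon_1\epsilon_2$ times a unit for general $\ell'$. So the base ideal vanishes to order exactly 1 on a general arc transverse to $E_1$. Lifting the arc to $X'$, we see that some integral combination of the $n_i$ equals 1. Hence $H$ is primitive in $H^2(X')$.

Suppose that $[C]_*\alpha$ is divisible by a prime $p$ in $H^2(X)$. By \eqref{H2N} we have $\alpha \equiv kh^2 \pmod p$ for some $k$. Then $kH$ is divisible by $p$, so $p$ divides $k$, and hence $p$ divides $\alpha$. Thus the cokernel of $[C]_*$ is torsion-free.

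It follows that $[C]_*T(Y) = T(X)$. Also $H^4(Y)$ surjects onto $H^2(X)/\NS(X)$, with kernel the group $T(Y)^\perp$ of Hodge classes. Because $H^4(Y)$ is unimodular,
\[ \bigl[H^2(X) : \NS(X) \oplus T(X)\bigr] = \bigl[H^4(Y) : T(Y)^\perp \oplus T(Y)\bigr] = |\disc T(Y)|. \]
Define $q$ on $T(X)$ by transporting minus the intersection pairing. By this computation and the Hodge--Riemann relations on $Y$, it satisfies \eqref{normalize}.

\subsection{Proof of Theorem \ref*{period}: the Fujiki relation} \label{fujiki_sec}

It remains to check \eqref{fujiki}. Put $n = 3d+1$, and regard $H^4(Y)$ as a subgroup of $H^2(X)$. We write $(\alpha \cdot \alpha)$ for the intersection number on $Y$, and $\alpha^k$ for the cup power on $X$.

For every smooth $Y$, the stack $\Mbar_{0,0}(Y,d)$ is irreducible of the expected dimension $n$ \cite{cs}. These stacks are thus local complete intersections, generically reduced, and they form a flat proper family over the space of smooth cubics. The Abel--Jacobi classes on $X$ are, rationally, pulled back from $\Mbar_{0,0}(Y,d)$. So if $\beta$ is a class pulled back from $\Mbar_{0,0}(\P^5,d)$, the polynomial $\int_X \alpha^k\beta$ on $H^4_\prim(Y,\C)$ is invariant under parallel transport. The monodromy group has finite index in the orthogonal group of $H^4_\prim(Y,\Z)$ \cite{beauville}, so its Zariski closure contains the special orthogonal group. Hence
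\begin{equation} \label{invariant}
\int_X \alpha^k \beta = \begin{cases} c\,(\alpha\cdot\alpha)^{k/2} & k \text{ even}, \\ 0 & k \text{ odd}, \end{cases}
\end{equation}
where $c$ depends on $d$, $k$, and $\beta$ but not on $Y$. This use of monodromy is familiar in Gromov--Witten theory; see for example \cite{hu}.

We can take $\beta$ to be a power of $H$. Since $H$ is the pullback of an ample class by a birational morphism,
\[ \int_X (\sigma+\bar\sigma)^{2k}H^{n-2k} = \binom{2k}{k} \int_X \sigma^k\bar\sigma^k H^{n-2k} \]
is non-zero exactly when $\sigma^k \ne 0$. So by \eqref{invariant} the generic rank $2r$ of $\sigma$ does not depend on $Y$. We claim that
\begin{equation} \label{ranks}
2r = \begin{cases} 4,\ 4,\ 8,\ 10 & \text{for } d = 1,2,3,4, \\ 3d+1 & \text{for odd } d \ge 5, \\ 3d & \text{for even } d \ge 6. \end{cases}
\end{equation}
As $h^{2,0}(X)=1$, it is enough to find some 2-form of this rank when $Y$ is very general. For $d \ge 5$ this is the theorem of de Jong and Starr \cite[Thm.~1.2]{djs}. For $d \le 3$ the variety $R_d$ dominates $F$ or $Z$. For $d=4$ we use the following result of Harris, Roth, and Starr \cite{hrs} (see also \cite{im}): on any smooth cubic threefold, the Abel--Jacobi map from the eight-dimensional space of rational normal quartics to the intermediate Jacobian is dominant, and its general fiber is a rationally connected threefold. A general curve $\Gamma \in R_4$ spans a smooth hyperplane section of $Y$. Taking the Abel--Jacobi image of $3\Gamma-4h^2$ in that threefold, we get a dominant rational map from $R_4$ to the hyperk\"ahler tenfold of \cite{lsv}. This proves \eqref{ranks}.\medskip

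\emph{Case 1: $d \le 4$ or $d$ odd.} For every $Y$, the base $W$ of the maximal rationally connected fibration of $X$ has dimension $2r$. Indeed $\sigma$ descends to $W$, so $\dim W \ge 2r$, which suffices when $2r=n$. For $d=2,3,4$, a general curve moves in a rationally connected family of dimension $n-2r$. These families are the $\P^3$ of conics residual to a line, the net of twisted cubics on a smooth cubic surface, and the threefold above.

Take $W$ smooth and projective, and change the model so that $X \to W$ is a morphism. The image of $H^2(W,\C)$ contains $\sigma$, so the image of $H^2(W,\Q)$ contains $T(X)$. Thus for $\alpha \in T(X)$ the class $\alpha^{2r}$ is a multiple of the class of a fiber. Now multiply by $H^{n-2r}$ and apply \eqref{invariant}, in which $c \ne 0$. We find that the multiple is proportional to $(\alpha\cdot\alpha)^r$.\medskip

\emph{Case 2: $d \ge 6$ even.} Here $2r = n-1$, and we use the model of \S\ref{mukai}. By Poincar\'e duality, it suffices to show that $\int_X \alpha^{n-1}\beta$ is a constant multiple of $(\alpha\cdot\alpha)^r$ for $\beta$ in a spanning set of $H^2(X,\Q)$. By \eqref{iso1} and \eqref{boundary}, this space is spanned by $H$, by $H^4_\prim(Y)$, and by the $D_i$. For $\beta = H$ we apply \eqref{invariant}. For $\beta \in H^4_\prim(Y)$ the integral is zero, as we see by polarizing \eqref{invariant} with $k=n$ odd. If $\beta = D_i$ is contracted by the map to the Chow variety, the integral is again zero, since the family of cycles over $D_i$ comes from a variety of smaller dimension.

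Suppose then that the image of $D_i$ in the Chow variety has dimension $3d$. Let its general point be supported on $k$ irreducible curves, of degrees $b_1,\dotsc,b_k$. Order them so that each meets an earlier one; any of them can be put first. Lemma \ref{dims}(a) and (c) give
\[ 3d \le (3b_1+1) + \sum_{l \ge 2} (3b_l-1) = 3\sum_l b_l + 2 - k, \]
and the right-hand side drops by 2 if one of the curves is not free. So the cycle is reduced, its components are free, and $k \le 2$. As $D_i$ misses $R_d$, we have $k=2$.

By Lemma \ref{dims}(d), the stable maps of this kind with given degrees $\{b_1,b_2\}$ form an irreducible set, and they are smooth points of the coarse Kontsevich space. Pull back to $X$ the boundary divisor $\Delta_{b_1,b_2}$ of $\Mbar_{0,0}(\P^5,d)$. The result is therefore a positive multiple of $D_i$ plus divisors that are contracted in the Chow variety. So \eqref{invariant} with $\beta = \Delta_{b_1,b_2}$ gives the claim for $D_i$. This completes the proof of Theorem \ref{period}.

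\section{Proof of Theorem \ref*{torelli}}

Let $X$ and $X'$ be models of $R_d(Y)$ and $R_e(Y')$. By hypothesis there is a smooth projective variety $W$ with birational morphisms to $X \times \P^k$ and to $X' \times \P^l$ for some $k$ and $l$. Pullback embeds $H^*(X,\Q)$ as a subring of $H^*(W,\Q)$, and $H^2(W,\Z)$ is the direct sum of $H^2(X,\Z)$ and a free group generated by divisor classes. Hence $T(W) = T(X)$, the holomorphic 2-forms on $W$ and $X$ have the same generic rank, and the index in \eqref{normalize} is the same for both. So the Fujiki form of $X$ is a Fujiki form for $W$. The same holds for $X'$.

Comparing ranks in \eqref{ranks} gives (a). Since $W$ has only one Fujiki form, Theorem \ref{period} shows that the composition
\[ T(Y) \cong T(X) = T(W) = T(X') \cong T(Y') \]
is a Hodge isometry, which gives (b).

If $Y$ lies in no Noether--Lefschetz divisor, then $T(Y)$ has rank 22, so (b) is a Hodge isometry $H^4_\prim(Y,\Z) \cong H^4_\prim(Y',\Z)$. These lattices have discriminant group $\Z/3$. So after a possible change of sign, the isometry extends to $H^4(Y,\Z) \cong H^4(Y',\Z)$ and preserves $h^2$. Voisin's Torelli theorem \cite{voisin} now gives $Y \cong Y'$, proving (c).

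\begin{thebibliography}{99}
\small

\bibitem{ag} N.~Addington and F.~Giovenzana. On the period of Lehn, Lehn, Sorger, and van Straten's symplectic eightfold. arXiv:2003.10984.

\bibitem{at} N.~Addington and R.~Thomas. Hodge theory and derived categories of cubic fourfolds. \emph{Duke Math. J.} 163, 2014.

\bibitem{beauville} A.~Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. In \emph{Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194. Springer, 1986.

\bibitem{bd} A.~Beauville and R.~Donagi. La vari\'et\'e des droites d'une hypersurface cubique de dimension 4. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 301, 1985.

\bibitem{beraldo} D.~Beraldo. Stability for holomorphic spheres in rationally connected varieties. arXiv:2612.51002.

\bibitem{bs} T.~Browning and W.~Sawin. A geometric version of the circle method. \emph{Ann. of Math.} 191, 2020.

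\bibitem{cjs} R.~Cohen, J.~Jones, and G.~Segal. Stability for holomorphic spheres and Morse theory. In \emph{Geometry and topology: Aarhus}, Contemp. Math. 258. AMS, 2000.

\bibitem{cs} I.~Coskun and J.~Starr. Rational curves on smooth cubic hypersurfaces. \emph{Int. Math. Res. Not.}, 2009.

\bibitem{dltt} R.~Das, B.~Lehmann, S.~Tanimoto, and P.~Tosteson. Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces. arXiv:2506.17071.

\bibitem{djs} A.~J. de Jong and J.~Starr. Cubic fourfolds and spaces of rational curves. \emph{Illinois J. Math.} 48, 2004.

\bibitem{hamm} H.~Hamm. Lokale topologische Eigenschaften komplexer R\"aume. \emph{Math. Ann.} 191, 1971.

\bibitem{hrs} J.~Harris, M.~Roth, and J.~Starr. Abel--Jacobi maps associated to smooth cubic threefolds. arXiv:math/0202080.

\bibitem{hu} X.~Hu. Big quantum cohomology of Fano complete intersections. arXiv:1501.03683.

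\bibitem{im} A.~Iliev and D.~Markushevich. The Abel--Jacobi map for a cubic threefold and periods of Fano threefolds of degree 14. \emph{Doc. Math.} 5, 2000.

\bibitem{kawamata} Y.~Kawamata. On effective non-vanishing and base-point-freeness. \emph{Asian J. Math.} 4, 2000.

\bibitem{kollar} J.~Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem{lsv} R.~Laza, G.~Sacc\`a, and C.~Voisin. A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold. \emph{Acta Math.} 218, 2017.

\bibitem{lt} B.~Lehmann and S.~Tanimoto. Geometric Manin's conjecture and rational curves. \emph{Compos. Math.} 155, 2019.

\bibitem{llsvs} Ch.~Lehn, M.~Lehn, Ch.~Sorger, and D.~van Straten. Twisted cubics on cubic fourfolds. \emph{J. Reine Angew. Math.} 731, 2017.

\bibitem{lpz2} C.~Li, L.~Pertusi, and X.~Zhao. Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations. \emph{Adv. Math.} 408, 2022.

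\bibitem{lpz} C.~Li, L.~Pertusi, and X.~Zhao. Twisted cubics on cubic fourfolds and stability conditions. arXiv:1802.01134.

\bibitem{segal} G.~Segal. The topology of spaces of rational functions. \emph{Acta Math.} 143, 1979.

\bibitem{vassiliev} V.~Vassiliev. \emph{Complements of discriminants of smooth maps: topology and applications}. AMS, 1992.

\bibitem{voisin} C.~Voisin. Th\'eor\`eme de Torelli pour les cubiques de $\P^5$. \emph{Invent. Math.} 86, 1986. Erratum, ibid. 172, 2008.

\end{thebibliography}

\end{document}
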